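\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\dv}{div}

\title[Symmetric measures in higher dimensions]{$\Omega$-symmetric measures in higher dimensions and a question of Mattila and Preiss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

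\begin{abstract}
Let $\Omega:\bS^{d-1}\to\R^m$ be odd and nowhere vanishing. Let $\mu\ne0$ be a measure on $\R^d$ with positive lower and finite upper $s$-density, for which the singular integral with kernel $\Omega(x/|x|)|x|^{-s}$ has principal values almost everywhere. Mattila and Preiss asked for which kernels $\mu$ must be rectifiable. We show that the answer depends on the regularity of $\Omega$. If $\Omega$ is $C^\infty$ and $s\le2$, or if $\Omega$ is real analytic and $s$ is arbitrary, then $s$ is an integer and $\mu$ has a flat tangent measure at almost every point. Under an explicit first order condition on $\Omega$, the measure is rectifiable. The codimension is arbitrary, and $\Omega$ need not be close to the identity. On the other hand, for every $s>4$ all these conclusions fail for some odd homeomorphism of a sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

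Mattila \cite{mat95} proved that, under natural density assumptions, the existence of principal values of the Cauchy transform forces a measure to be rectifiable. Mattila and Preiss \cite{MP} did the same for the Riesz transforms, and Tolsa \cite{tolsa} later removed the assumption on the lower density. The proofs in \cite{mat95,MP} pass to tangent measures, which satisfy a symmetry condition, and then exploit the linearity of the numerator of the Riesz kernel. In \cite[Remark 4.4 (2)]{MP} the authors ask which other kernels could be used.

In the plane, Huovinen \cite{huo} treated the kernels $z^k/|z|^{k+1}$ with $k$ odd, and linear combinations of them; see also Jaye and Merch\'an \cite{JM2}. Villa \cite{villa} treated the kernels $\Omega(z/|z|)/|z|$, where $\Omega$ is an odd $C^2$ map of the circle with bi-Lipschitz constant close to $1$. In higher dimensions there are results for a class of analytic kernels when $d-1<s<d$ \cite{JM1}, for analytic kernels on self-similar sets \cite{CU}, and for anisotropic Riesz kernels \cite{CGTW}. Here we consider general kernels and general measures, in any codimension.

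Throughout, $\Omega:\bS^{d-1}\to\R^m$ is odd and continuous. We extend it to $\R^d\setminus\{0\}$ by $\Omega(x)=\Omega(x/|x|)$.

\begin{definition}
A Radon measure $\nu$ on $\R^d$ is \emph{$\Omega$-symmetric} if
\[
\int_{B(x,r)}|y-x|\,\Omega(y-x)\,d\nu(y)=0\quad\text{for all }x\in\spt\nu,\ r>0 .
\]
It is \emph{Ahlfors $s$-regular} with constant $C_0$ if $\nu\neq0$ and $C_0^{-1}r^s\le\nu(B(x,r))\le C_0r^s$ for the same $x$ and $r$. It is \emph{flat} if $\nu=c\cH^n|_V$ for an $n$-plane $V$ and some $c>0$.
\end{definition}

Set $\nu_{x,r}(A)=r^{-s}\nu(x+rA)$. By a \emph{limit} of $\nu$ we mean a weak limit of measures $\nu_{x_i,r_i}$, where $x_i\in\spt\nu$ and $r_i>0$.

\begin{theorem}\label{t:sym}
Suppose that $\Omega$ vanishes nowhere and that one of the following holds.
\begin{itemize}
\item[(A)] $\Omega$ is real analytic and $0<s\le d$.
\item[(S)] $\Omega$ is $C^\infty$ and $0<s\le2$.
\end{itemize}
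Then every Ahlfors $s$-regular $\Omega$-symmetric measure has a flat limit. In particular, such measures exist only if $s$ is an integer.
\end{theorem}

\begin{definition}
We call $\Omega$ \emph{$n$-nondegenerate} if for every $n$-dimensional subspace $V$ and every nonzero $v\in V^\perp$,
\[
\int_{V\cap\bS^{d-1}}\partial_v\Omega\,d\cH^{n-1}\ne0 .
\]
\end{definition}

\begin{theorem}\label{t:pv}
Let $\Omega$ and $s$ be as in Theorem \ref{t:sym}. Let $\mu\ne0$ be a finite Borel measure on $\R^d$ such that, for $\mu$-almost every $x$,
\begin{equation}\label{e:dens}
0<\liminf_{r\to0}\frac{\mu(B(x,r))}{r^s}\le\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s}<\infty
\end{equation}
and the limit
\begin{equation}\label{e:pv}
\lim_{\epsilon\downarrow0}\int_{\R^d\setminus B(x,\epsilon)}\frac{\Omega(x-y)}{|x-y|^s}\,d\mu(y)
\end{equation}
exists in $\R^m$. Then $s$ is an integer $n$, and $\mu$ has a flat tangent measure at almost every point. If $\Omega$ is also $n$-nondegenerate, then $\mu$ is $n$-rectifiable.
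\end{theorem}

Topological assumptions on $\Omega$ cannot replace its regularity.

\begin{theorem}\label{t:counter}
For every real $s>4$ there are an integer $d$, an odd homeomorphism $\Omega:\bS^{d-1}\to\bS^{d-1}$, and an Ahlfors $s$-regular $\Omega$-symmetric measure $\nu$ on $\R^d$ with no flat limit. When $s$ is an integer, $\nu$ is purely $s$-unrectifiable.
\end{theorem}

The restriction of this $\nu$ to an open ball satisfies \eqref{e:dens} and \eqref{e:pv} almost everywhere, since the integrals over small annuli vanish identically.

\begin{remark}
As $\partial_v\Omega$ is even, $\Omega$ is $1$-nondegenerate exactly when it is an immersion. So for $n=1$, Theorem \ref{t:pv} covers every smooth odd bi-Lipschitz map of the sphere, whatever its constant and whatever $d$. For general $n$, nondegeneracy is a $C^1$-open condition. It holds, for instance, if $m=d$ and $\langle\partial_v\Omega(\theta),v\rangle>0$ for all nonzero $v\perp\theta$.
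\end{remark}

\begin{remark}
Nondegeneracy is used only to show that a symmetric measure which is flat at infinity is flat. That statement is false without it. Take $\Omega(t,z)=(t,z^3)$ on the unit sphere of $\R\times\C$, and let $\nu$ be length on the three lines $\R\times\{z:z^3=1\}$. The first component cancels under reflection in $t$. The second cancels because $(\omega-1)^3+(\omega^2-1)^3=0$ for $\omega=e^{2\pi i/3}$.
\end{remark}

\begin{remark}
These results do not answer the question of Mattila and Preiss completely. We do not know whether (S) can be extended to $s>2$, nor whether nondegeneracy is needed for rectifiability. We also assume more derivatives than \cite{villa} does, and we claim only continuity for the kernel in Theorem \ref{t:counter}.
\end{remark}

\subsection{Outline}
If Theorem \ref{t:sym} fails, there is a symmetric measure whose support is far from hyperplanes at every location and scale. Smallness of holomorphic functions propagates from such a set. This allows us to move the centre slightly off the support in the symmetry condition, tested at a high radial frequency. Averaging over the centres isolates a small cap of the sphere, on which some component of $\Omega$ has a sign. As a result, spheres centred on the support cannot touch it in certain ways (Section \ref{s:prep}). Sections \ref{s:an} and \ref{s:sm} show that such a contact must nevertheless occur. Theorem \ref{t:pv} is proved in Sections \ref{s:flat} and \ref{s:pv}. Section \ref{s:counter}, which contains the proof of Theorem \ref{t:counter}, is independent of the rest.

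Playing a tangency against the microlocal regularity of spherical means is the idea behind the support theorems of Agranovsky and Quinto \cite{AQ}. In our case the centres lie on a fractal.

\section{Preliminaries}

\subsection{Notation}
We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. The orthogonal projection onto a subspace $W$ is $P_W$. Balls in $\C^d$ are denoted by $B_\C$, and $z^2=\sum z_k^2$ for $z\in\C^d$.

If $\nu$ is Ahlfors regular and $\Omega$-symmetric, the image of $\Omega(y-x)\,d\nu(y)$ under $y\mapsto|y-x|^2$ is zero. Hence
\begin{equation}\label{e:sym}
\int\Omega(y-x)\,\phi(|y-x|^2)\,d\nu(y)=0\qquad(x\in\spt\nu)
\end{equation}
whenever $\phi(|\cdot-x|^2)\in L^1(\nu)$. Conversely, \eqref{e:sym} for all $\phi\in C_c^\infty(0,\infty)$ implies symmetry.

\subsection{Limits and minimal families}
Closed sets converge in the local Hausdorff sense. A \emph{limit} of a closed set $F$ is a limit of sets $(F-x_i)/r_i$ with $x_i\in F$ and $r_i>0$. A limit of a limit of $F$ is a limit of $F$. A limit of a subset of $F$ is contained in a limit of $F$.

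Let $\cS=\cS(s,C_0)$ be the set of $\Omega$-symmetric measures which are Ahlfors $s$-regular with constant $C_0$ and have $0$ in their support. It is weakly compact, and weak convergence in $\cS$ implies convergence of supports. It is also \emph{invariant}: if $\nu\in\cS$, $x\in\spt\nu$ and $r>0$, then $\nu_{x,r}\in\cS$.

A nonempty closed set $E\subset\R^d$ is \emph{$\gamma$-diffuse} if, for all $x\in E$ and $r>0$, the set $E\cap\overline B(x,r)$ contains the vertices of a simplex of volume at least $\gamma r^d$. This property passes to limits.

\begin{lemma}\label{l:min}
Suppose that some measure in $\cS$ has no flat limit. After replacing $\R^d$ by a subspace and restricting $\Omega$ to it, there is a nonempty compact invariant family $\mathcal F\subset\cS$, containing no flat measure, whose family of supports $\cE$ has the following properties.
\begin{enumerate}
\item If $E,E'\in\cE$ and $y\in E$, then $(E-y_i)/r_i\to E'$ for some $y_i\in E$ with $y_i\to y$ and some $r_i\to0$. Every limit of $E$ belongs to $\cE$.
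\item There is $\gamma>0$ such that every $E\in\cE$ is $\gamma$-diffuse.
\item $\R^d\notin\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Zorn's lemma, the set of limits of the given measure contains a minimal nonempty compact invariant family $\mathcal F$. For $\nu\in\mathcal F$ and $y\in\spt\nu$, the limits of $\nu_{y_i,r_i}$ with $y_i\to y$ and $r_i\to0$ form a nonempty compact invariant subfamily. This gives (1).

Let $H$ be a subspace of least dimension containing some $E\in\cE$. By (1), it contains all of them, and we rename it $\R^d$. If (2) failed, compactness would give $E\in\cE$ with $E\cap B(0,1)$ contained in a hyperplane. Blowing up at $0$ would contradict the choice of $H$.

Finally, if $\spt\nu=\R^d$ for some $\nu\in\mathcal F$, then $s=d$ and $\nu$ is comparable to Lebesgue measure. Its blow-up at a Lebesgue point is flat, which is excluded.
\end{proof}

\subsection{Propagation of smallness}
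The following lemma is proved in the Appendix.

\begin{lemma}\label{l:remez}
There is $\kappa=\kappa(d,\gamma)\in(0,1)$ with the following property. Let $E$ be $\gamma$-diffuse, $x\in E$ and $\rho>0$. Suppose that $f$ is holomorphic with $|f|\le A$ on $B_\C(x,3\rho)$, and that $|f|\le\epsilon$ on $E\cap B(x,\rho)$. Then $|f|\le\epsilon^\kappa A^{1-\kappa}$ on $\overline B_\C(x,\rho)$.
\end{lemma}

\section{Two preparatory lemmas}\label{s:prep}

In this section $\Omega$ is $C^\infty$ and nowhere vanishing, $\nu\in\cS$ and $E=\spt\nu$. Given $\chi\in C_c^\infty(0,\infty)$, put $a(w)=\Omega(w)\chi(|w|^2)$ and
\[
F(x,\tau)=\int a(y-x)\,e^{i\tau|y-x|^2}\,d\nu(y),\qquad x\in\R^d,\ \tau\in\R .
\]
This function is bounded. By \eqref{e:sym}, it vanishes for $x\in E$.

\begin{lemma}\label{l:decay}
Suppose that $E$ is $\gamma$-diffuse.
\begin{enumerate}
\item For all $M$ and $N$, we have $F(x',\tau)=O(|\tau|^{-N})$ as $|\tau|\to\infty$, uniformly for $\dist(x',E)\le M|\tau|^{-1}\log|\tau|$.
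\item If $\Omega$ is real analytic, there is $\rho>0$ such that the same holds uniformly for $\dist(x',E)\le\rho$.
\end{enumerate}
The constants, including $\rho$, depend on $\nu$ only through $s$, $C_0$ and $\gamma$.
\end{lemma}

\begin{proof}
Fix $x\in E$.

(1) Let $a_\tau$ be obtained from $a$ by a smooth cutoff of its Fourier transform which equals $1$ on $B(0,|\tau|/2)$ and is supported in $B(0,|\tau|)$. Then $a_\tau$ is entire, $|a_\tau(w)|\lesssim e^{|\tau||\operatorname{Im}w|}$, and $\|a-a_\tau\|_{L^\infty(\R^d)}=O(|\tau|^{-N'})$ for every $N'$. For a large fixed $R$, put
\[
f(z)=\int_{B(x,R)}a_\tau(y-z)\,e^{i\tau(y-z)^2}\,d\nu(y),\qquad\rho=M|\tau|^{-1}\log|\tau| .
\]
On $B_\C(x,3\rho)$ we have $|f|\lesssim|\tau|^{CM}$. At the real points of this ball, $f=F(\cdot,\tau)+O(|\tau|^{-N'})$. Lemma \ref{l:remez}, applied to each component, gives $|f|\lesssim|\tau|^{CM-\kappa N'}$ on $\overline B(x,\rho)$. It remains to take $N'$ large.

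(2) Let $\spt\chi\subset[t_1,t_2]\subset(0,\infty)$ and $\mathcal A=\{w:t_1/4\le|w|^2\le4t_2\}$. The map $\Omega$ has a bounded holomorphic extension to a complex neighbourhood of $\mathcal A$. For $t_0\in[t_1,t_2]$, small $\rho$ and $z\in B_\C(x,3\rho)$, put
\[
f(z)=\int_{x+\mathcal A}\Omega(y-z)\exp\Big(i\tau(y-z)^2-|\tau|\big((y-z)^2-t_0\big)^2\Big)\,d\nu(y).
\]
Then $|f|\lesssim e^{C\rho|\tau|}$. For real $z$, let $J(z,t_0)$ be the same integral over all of $\R^d$. It differs from $f(z)$ by $O(e^{-c|\tau|})$, and it vanishes for $z\in E$. Here $c$ and $C$ do not depend on $\rho$. Fix $\rho<\kappa c/(2C)$. By Lemma \ref{l:remez}, $J(z,t_0)=O(e^{-\kappa c|\tau|/2})$ for $z\in\overline B(x,\rho)$.

Now let $\chi_\tau=\sum_{k<N}(-4|\tau|)^{-k}\chi^{(2k)}/k!$. Taylor expansion of the heat semigroup gives
\[
\sqrt{|\tau|/\pi}\int\chi_\tau(t_0)\,e^{-|\tau|(t-t_0)^2}\,dt_0=\chi(t)+O\big(|\tau|^{-N}(1+|t|)^{-d}\big).
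\]
Therefore $F(z,\tau)=\sqrt{|\tau|/\pi}\int\chi_\tau(t_0)J(z,t_0)\,dt_0+O(|\tau|^{-N})$, and (2) follows.
\end{proof}

The next lemma is where the positivity of $\nu$ is played against the decay of $F$.

\begin{lemma}\label{l:touch}
Let $W$ be a subspace, $x\in\R^d$ and $y_0\in E\setminus\{x\}$, and let $\chi=1$ near $|y_0-x|^2$. Suppose that there is $c>0$ such that, for all $M$ and $N$, we have $F(x',\tau)=O(|\tau|^{-N})$ uniformly for
\[
\dist\big(x',(x+W)\cap B(x,c)\big)\le M|\tau|^{-1}\log|\tau| .
\]
Then there is no $A\ge0$ for which $y_0$ is a local minimum on $E$ of
\begin{equation}\label{e:touch}
y\mapsto|y-x|^2+A|P_W(y-y_0)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there is such an $A$. Write $w=y-y_0$ and $t(y)=|y-x|^2-|y_0-x|^2$. Replace $a$ and $F$ by their components in the direction of $\Omega(y_0-x)$. Then there are $\eta,c_0>0$ such that
\begin{equation}\label{e:loc}
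t(y)\ge-A|P_Ww|^2\quad\text{and}\quad a(y-x)\ge c_0\qquad(y\in E,\ |w|<\eta).
\end{equation}
Fix an even integer $N>8s+4$. Let $\lambda$ be large and put $L=(s+1)\log\lambda$. Let $\zeta=\zeta_1+\zeta_2$, where $\zeta_1,\zeta_2$ are independent centred Gaussian vectors with covariances $L\eta^{-2}I$ and $A\lambda P_W$. Thus
\[
g(w):=\mathbb E\,e^{-2i\langle\zeta,w\rangle}=\exp\big(-2L\eta^{-2}|w|^2-2A\lambda|P_Ww|^2\big).
\]

Let $|\tau|\ge\lambda^{3/4}$ and $x'=x+\zeta/\tau$. If $M$ is large, then outside an event of probability $O(\lambda^{-N})$ we have $|\zeta_1|\le M\log|\tau|$ and $|\zeta_2/\tau|<c$. So the hypothesis gives
\[
\mathbb E\big[e^{-i\tau|y_0-x'|^2}F(x',\tau)\big]=O(\lambda^{-N/4}).
\]
Observe that $\tau(|y-x'|^2-|y_0-x'|^2)=\tau t(y)-2\langle\zeta,w\rangle$. Expand $a(y-x-\zeta/\tau)$ by Taylor's formula. As a function of $y$, the remainder is $O(|\zeta/\tau|^N)$ and is supported in two balls of bounded radius. Since $\mathbb E|\zeta/\tau|^N\lesssim\lambda^{-N/4}$, we obtain
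\begin{equation}\label{e:fixedtau}
\sum_{|\beta|<N}\frac{(2i\tau)^{-|\beta|}}{\beta!}\int\partial^\beta a(y-x)\,\partial^\beta g(w)\,e^{i\tau t(y)}\,d\nu(y)=O(\lambda^{-N/4}).
\end{equation}

Choose $G\in C^\infty(\R)$ with $G(u)=0$ for $u\le-1$ and $G(u)=e^{-u}$ for $u\ge0$, and write $G(u)=\int\widehat G(\xi)e^{i\xi u}\,d\xi$. Put $\tau=\lambda\xi$, multiply the left side of \eqref{e:fixedtau} by $(i\xi)^N\widehat G(\xi)e^{i\xi L}$, and integrate over $\xi\in\R$. For $|\xi|\ge\lambda^{-1/4}$ we use \eqref{e:fixedtau}. For $|\xi|<\lambda^{-1/4}$ we use $|\partial^\beta g|\lesssim\lambda^{|\beta|/2}$, which bounds each term by a constant times $|\xi|^{N-|\beta|}\lambda^{-|\beta|/2}\le\lambda^{-N/4}$. The result is
\[
\int T\,d\nu=O(\lambda^{-N/4}),\qquad
T(y)=\sum_{|\beta|<N}\frac{\partial^\beta a(y-x)\,\partial^\beta g(w)}{\beta!\,(2\lambda)^{|\beta|}}\,G^{(N-|\beta|)}\big(\lambda t(y)+L\big).
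\]

The function $T$ is supported in a fixed ball, and $|T|\lesssim g$ there. So the region $\{g\le e^{-2L}\}$ contributes $O(e^{-2L})$ to the integral.

If $y\in E$ and $g(w)>e^{-2L}$, then $|w|<\eta$ and $A\lambda|P_Ww|^2<L$. By \eqref{e:loc}, $\lambda t(y)+L>0$. Moreover $|\partial^\beta g|\lesssim(\lambda L)^{|\beta|/2}g$ at such points. Hence
\[
T(y)=e^{-\lambda t(y)-L}\,g(w)\,\big(a(y-x)+o(1)\big)>0 .
\]
In particular $T\gtrsim e^{-L}$ on $E\cap B(y_0,1/\lambda)$. The lower regularity of $\nu$ now gives
\[
\lambda^{-2s-1}=e^{-L}\lambda^{-s}\lesssim\lambda^{-2s-2}+\lambda^{-N/4},
\]
which is false for large $\lambda$.
\end{proof}

\section{Case when $\Omega$ is analytic}\label{s:an}

We begin with a geometric lemma. Let $L$ be a subspace, $P=P_L$ and $Q=I-P$. We say that a nonempty closed set $X$ \emph{lifts over $L$} with constant $A$ if for all $y\in X$ and $u\in L$ there is $y'\in X$ with
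\[
P(y'-y)=u,\qquad|Q(y'-y)|\le A|u| .
\]
This property passes to limits. The proof below uses an extremal slope, in the spirit of \cite{preiss90}.

\begin{lemma}\label{l:planes}
If $X$ lifts over $L$, then some limit of $X$ contains a subspace of dimension $\dim L$.
\end{lemma}

\begin{proof}
We use induction on $\dim L$. Let $A$ be the least admissible constant. If $A=0$, and in particular if $L=\{0\}$, then $X$ contains a translate of $L$. So let $A>0$.

Rescaling almost extremal pairs $(y,u)$, we find a unit vector $e\in L$ and a limit $X_1\ni0$ of $X$ such that
\begin{equation}\label{e:extremal}
|Qz|+A|Pz-e|\ge A\qquad(z\in X_1).
\end{equation}
Indeed, in the rescaled sets every point over the unit vector $u$ has $|Qz|\ge A-o(1)$, and any other point can be lifted to a point over $u$. Lifting $e/2$ from $0$ gives $z_0\in X_1$ with $Pz_0=e/2$ and $|Qz_0|\le A/2$. So equality holds in \eqref{e:extremal} at $z_0$, and $Qz_0=An/2$ for a unit vector $n\perp L$. Blowing up at $z_0$ gives a limit of $X$ contained in $\{h\ge0\}$, where $h(z)=\langle n-Ae,z\rangle$.

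The limits of $X$ contained in $\{h\ge0\}$ form a compact family. By Zorn's lemma, one of them, $Y$, has a contact set $Z=Y\cap\{h=0\}$ which is maximal for inclusion. Put $b=e+An$, so that $h(b)=0$.

Let $z\in Z$, $v\in L\cap e^\perp$ and $T>0$. Lifting $Te+v$ from $z$ gives a point $z+Tb+v+w\in Y$, where $w\perp L$ and $|ATn+w|^2\le A^2(T^2+|v|^2)$. Since $h\ge0$ at this point, $\langle n,w\rangle\ge0$. It follows that
\[
|w|\le A|v|,\qquad0\le\langle n,w\rangle\le\frac{A|v|^2}{2T}.
\]
Taking $v=0$ shows that $Z+Tb\subset Z$; in particular $Tb\in Y$. Let $Y'$ be a limit of $Y-T_ib$ with $T_i\to\infty$. Then $Y'\subset\{h\ge0\}$, and its contact set contains $Z+\R b$. For all $z$ and $v$ as above, this contact set also contains a point $z+v+w$ with $w\perp L$ and $|w|\le A|v|$. By maximality, it equals $Z$.

Thus $Z=\R b+Z_1$, where $Z_1=Z\cap e^\perp$ lifts over $L\cap e^\perp$. By induction, a limit of $Z_1$ contains a subspace $V_1\subset e^\perp$ of dimension $\dim L-1$. Then $\R b+V_1$ lies in a limit of $Z$, and hence in a limit of $X$.
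\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sym} in case \textup{(A)}]
Suppose that the theorem fails, and take $\cE$ from Lemma \ref{l:min}. A unit vector $n$ is a \emph{normal} of $E$ at $y_0\in E$ if $\langle n,y-y_0\rangle\le C|y-y_0|^2$ for some $C$ and all $y\in E$ near $y_0$. Let $\mathcal N$ be the closure of the set of normals of members of $\cE$. Let $\mathcal D$ be the closure of the set of vectors $(x-y)/|x-y|$, where $x\ne y$ lie in a common member of $\cE$.

We claim that $\mathcal N\cap\mathcal D=\emptyset$. Suppose that $n$ lies in both, and let $\epsilon>0$. After rescaling, there are $E\in\cE$ and $x,y\in E$ with $|x-y-n|<\epsilon$. There is also $E'\in\cE$ with a normal $n'$ at $0$ such that $|n'-n|<\epsilon$. For small $t>0$, the origin is the unique point of $E'$ nearest to $tn'$. Approximate $E'$ as in Lemma \ref{l:min}(1), and take nearest points to $tn'$ in the approximating sets. This gives $y_0\in E\cap B(y,\epsilon)$ at which $E$ has a normal $n_0$ with $|n_0-n|<2\epsilon$.

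Put $x_0=y_0+n_0$, so that $\dist(x_0,E)<4\epsilon$. Fix $\chi$ equal to $1$ near $1$, and take $\epsilon<\rho/8$, with $\rho$ as in Lemma \ref{l:decay}(2). Then Lemma \ref{l:touch} applies at $x_0$ with $W=\R^d$. But $y_0$ is a local minimum of $|y-x_0|^2+A|y-y_0|^2$ on $E$ for large $A$. This contradiction proves the claim.

Now let $V$ be a subspace of largest dimension contained in some $E\in\cE$. By Lemma \ref{l:min}(2) and (3), there is $y_1\in E\setminus V$. Put $L=V+\R y_1$. The vectors $\pm(y_1-v)/|y_1-v|$, $v\in V$, are dense in the unit sphere of $L$. So this sphere lies in $\mathcal D$, and it is at positive distance from $\mathcal N$.

We check that $E$ lifts over $L$. Given $y\in E$ and $0\ne u\in L$, let $z$ minimise
\[
\phi(z)=|P_L(z-y)-u|+\epsilon\big(|z-y|^2+|u|^2\big)^{1/2}
\]
over $E$. Then $\epsilon|z-y|\le(1+\epsilon)|u|$. If $P_L(z-y)\ne u$, then $\phi$ is smooth near $z$, and $\nabla\phi(z)$ is within $\epsilon$ of a unit vector of $L$. Since $-\nabla\phi(z)/|\nabla\phi(z)|$ is a normal of $E$, this is impossible when $\epsilon$ is a sufficiently small constant. So $E$ lifts over $L$, and Lemma \ref{l:planes} contradicts the choice of $V$.
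\end{proof}

\section{Case when $\Omega$ is smooth}\label{s:sm}

Suppose that Theorem \ref{t:sym} fails in case (S), and take $\mathcal F$ and $\cE$ from Lemma \ref{l:min}. By Lemma \ref{l:decay}(1) and Lemma \ref{l:touch},
\begin{equation}\label{e:notouch}
\begin{gathered}
\text{if $E\in\cE$, $x+W\subset E$ and $y_0\in E\setminus\{x\}$,}\\
\text{then $y_0$ is not a local minimum of \eqref{e:touch} on $E$.}
\end{gathered}
\end{equation}
The centre must now lie exactly on $E$, so we need minima which survive perturbation.

Let $U$ be a bounded open set. We say that a continuous function $f$ has a \emph{well} on a closed set $X$ in $U$ if $X\cap U\ne\emptyset$ and
\[
\min_{X\cap\overline U}f<\inf_{X\cap\partial U}f ,
\]
where $\inf\emptyset=\infty$. In this case $f$ has a local minimum on $X$ in $U$. If $X_i\to X$ and $f_i\to f$ uniformly on $\overline U$, then $f_i$ has a well on $X_i$ in $U$ for large $i$.

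We call $\theta\in\R^d$ a \emph{corner direction} of $X$ if $\langle\theta,\cdot\rangle$ has a well on $X$ in some $U$. The corner directions form an open set. A corner direction of a limit of $X$ is a corner direction of $X$.

\begin{lemma}\label{l:corner}
Let $X\ne\emptyset$ be a closed set, no limit of which contains a line. Then every diffuse set $\Theta\subset\R^d$ contains a corner direction of $X$.
\end{lemma}

\begin{proof}
We use induction on the dimension of the span $H$ of $X-X$. If $X$ is a point, every vector is a corner direction. Otherwise, choose $\theta\in\Theta$ which is not orthogonal to $H$.

Suppose that there is $c>0$ such that, for all $y\in X$ and $r>0$, some $z\in X\cap B(y,r)$ satisfies $\langle\theta,z-y\rangle\le-cr$. Chaining such steps and letting $r\to0$, we obtain a nonconstant Lipschitz curve in $X$. Blowing up at a point where its derivative is nonzero gives a limit containing a line. So there is no such $c$. Consequently some limit of $X$ lies in $\{\langle\theta,\cdot\rangle\ge0\}$ inside the unit ball, and a further blow-up $X'\ni0$ lies entirely in this half-space.

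Put $X_1=X'\cap\theta^\perp\subset H\cap\theta^\perp$. Let $\Theta_1$ be a limit of $(\Theta-\theta)/\epsilon_i$, where $\epsilon_i\to0$. By induction, there is $v\in\Theta_1$ such that $\langle v,\cdot\rangle$ has a well on $X_1$ in some $U$. Choose $v_i\to v$ with $\theta+\epsilon_iv_i\in\Theta$, and put $f_i=\langle\epsilon_i^{-1}\theta+v_i,\cdot\rangle$. Since $\langle\theta,\cdot\rangle\ge0$ on $X'$, compactness gives
\[
\limsup_i\min_{X'\cap\overline U}f_i\le\min_{X_1\cap\overline U}\langle v,\cdot\rangle<\inf_{X_1\cap\partial U}\langle v,\cdot\rangle\le\liminf_i\inf_{X'\cap\partial U}f_i .
\]
So for large $i$, the vector $\theta+\epsilon_iv_i$ is a corner direction of $X'$, and hence of $X$.
\end{proof}

\begin{lemma}\label{l:line}
Some member of $\cE$ contains a line.
\end{lemma}

\begin{proof}
Suppose not, and let $E\in\cE$. By Lemma \ref{l:corner} with $\Theta=-E$, there is $x\in E$ such that $-x$ is a corner direction of $E$. Since $E$ has no isolated points, we may assume that $x\ne0$. Take $y_i\to0$ and $r_i\to0$ with $(E-y_i)/r_i\to E$. We have
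\[
\frac{|y_i+r_iz-x|^2-|y_i-x|^2}{2r_i}\longrightarrow\langle-x,z\rangle
\]
locally uniformly in $z$. So $|y-x|^2$ has local minima on $E$ arbitrarily near $0$. This contradicts \eqref{e:notouch} with $W=\{0\}$.
\end{proof}

\begin{lemma}\label{l:slices}
Suppose that $E\in\cE$ contains a line $W$ through $0$. For every $p\in W$, the slice $E_p=E\cap(p+W^\perp)$ contains a continuum joining $p$ to $\partial B(p,1)$ inside $\overline B(p,1)$.
\end{lemma}

\begin{proof}
It suffices to show that the components of $E_p$ are unbounded. A bounded component has a compact relatively open neighbourhood in $E_p$. In that case there is a bounded open set $U$ which meets $E_p$ while $\partial U$ does not. Thus $|P_Wy-p|^2$ has a well on $E$ in $U$.

By Lemma \ref{l:min}(2) and (3), $E\ne W$. Apply Lemma \ref{l:min}(1), with $E'=E$, at a point of $E\setminus W$. We find $p'\in W$ and an open set $U'$ disjoint from $W$ such that $|P_Wy-p'|^2$ has a well on $E$ in $U'$. Hence, for large $A$, the function
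\[
(A+1)|P_Wy-p'|^2+|P_{W^\perp}y|^2
\]
has a local minimum on $E$ at some $y_0\notin W$. Up to an additive constant, this function is \eqref{e:touch} with $x=(A+1)p'-AP_Wy_0\in W$. This contradicts \eqref{e:notouch}.
\end{proof}

So far we have not used that $s\le2$. We recall Eilenberg's inequality \cite[Theorem 7.7]{mattila}: for a line $W$ and any set $Z$,
\begin{equation}\label{e:eil}
\int_W^*\cH^1\big(Z\cap(p+W^\perp)\big)\,d\cH^1(p)\lesssim\cH^2(Z).
\end{equation}
We also recall that any two points of a continuum of finite length are joined in it by a rectifiable arc \cite[Chapter 3]{falconer}.

\begin{proof}[Proof of Theorem \ref{t:sym} in case \textup{(S)}]
By Lemma \ref{l:line}, there is $\nu\in\mathcal F$ whose support $E$ contains a line $W$ through $0$. Lemma \ref{l:slices} and \eqref{e:eil} give $\cH^2(E)>0$. So $s=2$, the measure $\nu$ is comparable to $\cH^2|_E$, and almost every slice has locally finite length.

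Let $\Gamma$ be the compact set of $A$-Lipschitz curves $\gamma:[0,1]\to E$ such that $\gamma(0)\in W\cap\overline B(0,1)$, $P_W\gamma$ is constant, and $|\gamma(1)-\gamma(0)|=1$. For large $A$, the starting points of these curves form a compact set $K\subset W$ of positive length. Choose a finite measure $\pi$ on $\Gamma$ whose image under $\gamma\mapsto\gamma(0)$ is $\cH^1|_K$. Define a vector measure $T$ by
\[
\int\langle\psi,dT\rangle=\int_\Gamma\int_0^1\langle\psi(\gamma(t)),\gamma'(t)\rangle\,dt\,d\pi(\gamma).
\]
Its divergence is the difference of the distributions of $\gamma(0)$ and $\gamma(1)$. This is a finite measure, and it is nonzero because $\gamma(0)\in W$ and $\gamma(1)\notin W$.

If $Z\subset E$ is a $\nu$-null Borel set, then by \eqref{e:eil} $\pi$-almost every curve meets $Z$ in a set of length zero. Hence $T=f\nu$ for some nonzero $f\in L^1(\nu;\R^d)$. We now blow up, as in \cite{alberti}. Choose a $\nu$-Lebesgue point $x$ of $f$ with $f(x)\ne0$ and $|\dv T|(B(x,r))=O(r^2)$. For $\psi\in C_c^1(\R^d)$,
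\[
r^{-2}\int\Big\langle\nabla\psi\Big(\frac{y-x}r\Big),dT(y)\Big\rangle=-r^{-1}\int\psi\Big(\frac{y-x}r\Big)\,d(\dv T)(y)=O(r).
\]
So a limit $\nu'\in\mathcal F$ of $\nu_{x,r}$, $r\to0$, is invariant under translations along $W'=\R f(x)$.

Write $\spt\nu'=W'+X$ with $X\subset(W')^\perp$. By \eqref{e:eil}, $X$ has locally finite length. By Lemma \ref{l:slices}, it contains a nontrivial continuum, and therefore a rectifiable arc. So $\spt\nu'$ contains a $2$-rectifiable set of positive measure. At almost every point of that set, the tangent measures of $\nu'$ are flat. This is impossible, since $\mathcal F$ contains no flat measure.
\end{proof}

\section{Measures which are flat at infinity are flat}\label{s:flat}

In this section $s=n$ is an integer, and $\Omega$ is $C^\infty$ and nowhere vanishing. We first consider measures of full dimension.

\begin{lemma}\label{l:leb}
Let $d=n$, $\nu_i\in\cS$ and $\epsilon_i\to0$. Suppose that $\dist(z,\spt\nu_i)\le8\epsilon_i$ for $|z|\le2$. If $(\nu_i)_{0,\epsilon_i}\to\nu$, then $\nu$ is a multiple of Lebesgue measure.
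\end{lemma}

\begin{proof}
The supports are uniformly diffuse, since an $n$-regular measure on $\R^n$ cannot be concentrated in a thin slab. Let $\chi=1$ on $[1/4,4]$, let $h\in C_c^\infty(\{1/2<|p|<2\})$, and let $b>0$. Put $\tau=b/\epsilon_i$, and let $F_i$ be the function of Section \ref{s:prep} for $\nu_i$. By Lemma \ref{l:decay}(1),
\[
\epsilon_i^{-n}\int h(p)\,e^{-i\tau|p|^2}F_i(-p,\tau)\,dp\longrightarrow0 .
\]
The left side equals $\int T_i\,d(\nu_i)_{0,\epsilon_i}$, where
\[
T_i(w)=e^{ib\epsilon_i|w|^2}\int h(p)\,a(p+\epsilon_iw)\,e^{2ib\langle p,w\rangle}\,dp .
\]
Integration by parts gives $|T_i(w)|\lesssim(1+|w|)^{-n-1}$, uniformly in $i$. Also $T_i(w)\to\int h(p)\Omega(p)e^{2ib\langle p,w\rangle}\,dp$ locally uniformly. So this last function has integral zero against $\nu$.

As $h$ and $b$ are arbitrary, $\Omega\widehat\nu=0$ away from the origin. Since $\Omega$ vanishes nowhere, $\nu$ has a polynomial density. This density is bounded, so it is constant.
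\end{proof}

Fix a metric for the weak convergence of Radon measures. Let $\delta(\nu)$ be the distance from $\nu$ to the compact set of flat measures in $\cS$.

\begin{proposition}\label{p:isolated}
Let $\Omega$ be $n$-nondegenerate. There is $\epsilon>0$, depending on $\Omega$, $n$ and $C_0$, such that if $\nu\in\cS$ and $\delta(\nu_{0,R})\le\epsilon$ for all $R\ge1$, then $\nu$ is flat.
\end{proposition}

\begin{proof}
Fix a nonzero $\chi\ge0$. For $\sigma\in\cS$, put $G_\sigma(x)=\int a(y-x)\,d\sigma(y)$. This function vanishes on $\spt\sigma$, and $\sigma\mapsto G_\sigma$ is continuous from $\cS$ to $C^2(\overline B(0,1))$. If $\sigma$ is flat with support $V$, and $v\perp V$, then
\[
\partial_vG_\sigma(0)=-c\int_{V\cap\bS^{d-1}}\partial_v\Omega\,d\cH^{n-1},\qquad c\sim1 .
\]
So $DG_\sigma(0)$ is injective on $V^\perp$, uniformly in $\sigma$. By the implicit function theorem, if $\delta(\sigma)$ is small, the zeros of $G_\sigma$ in a fixed ball about $0$ lie on an $n$-dimensional graph with bounded second derivatives.

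Apply this to $\sigma=\nu_{0,R}$, and write $E=\spt\nu$. We obtain $n$-dimensional subspaces $V_R$ with $\dist(y,V_R)\lesssim|y|^2/R$ for $y\in E\cap B(0,cR)$. Letting $R\to\infty$, we see that $E$ lies in an $n$-dimensional subspace, which we identify with $\R^n$.

Put
\[
h(r)=r^{-1}\max\{\dist(z,E):z\in\R^n,\ |z|\le r\},\qquad h^*=\sup_{r\ge1}h(r).
\]
Since supports converge in $\cS$, the number $h^*$ is as small as we like when $\epsilon$ is small. Suppose that $h^*>0$. Choose $r\ge1$ with $h(r)\ge h^*/2$, a point $z$ attaining $h(r)$, and a point $y\in E$ nearest to $z$. Then $|y|\le2r$. So every point of $\overline B(0,2)$ is within $4h^*\le8h(r)$ of $\spt\nu_{y,r}$. On the other hand, $\nu_{y,rh(r)}$ vanishes on an open ball of radius $1$ whose boundary contains $0$. By Lemma \ref{l:leb}, this cannot happen for arbitrarily small $\epsilon$.

Thus $E=\R^n$ if $\epsilon$ is small enough. Lemma \ref{l:leb}, applied to $\nu_i=\nu_{0,i}$ and $\epsilon_i=1/i$, now shows that $\nu$ is flat.
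\end{proof}

\section{The application to singular integrals}\label{s:pv}

We use the following facts about a measure $\mu$ satisfying \eqref{e:dens}. Let $\mathcal T(x)$ be the set of subsequential weak limits of $\mu_{x,r}$ as $r\to0$. For almost every $x$:
\begin{itemize}
\item The set $\mathcal T(x)$ is nonempty, and its elements are Ahlfors $s$-regular with a constant $C_0(x)$ and have $0$ in their support. The set $\Tan(\mu,x)$ of tangent measures consists of their positive multiples \cite[Chapter 14, in particular Lemma 14.7]{mattila}.
\item If $\nu\in\Tan(\mu,x)$, $y\in\spt\nu$ and $r>0$, then $\nu_{y,r}\in\Tan(\mu,x)$ \cite[Theorem 14.16]{mattila}. By a diagonal argument, every limit of $\nu$ is then in $\Tan(\mu,x)$.
\end{itemize}
We also use the Marstrand--Mattila criterion \cite[Theorem 16.7]{mattila}: if \eqref{e:dens} holds with $s=n$, and all tangent measures are flat at almost every point, then $\mu$ is $n$-rectifiable.

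\begin{proof}[Proof of Theorem \ref{t:pv}]
Fix a point $x$ at which these facts hold and \eqref{e:pv} exists. We first argue as in \cite{mat95,villa}. The integrals of $\Omega(y-x)|y-x|^{-s}$ with respect to $\mu$ over annuli centred at $x$ tend to $0$ with the outer radius. Integrating them against $\phi'$, for $\phi\in C_c^\infty(0,\infty)$, gives
\[
\int\Omega(y)|y|^{-s}\phi(|y|)\,d\mu_{x,r}(y)\longrightarrow0\qquad(r\to0).
\]
So every tangent measure satisfies \eqref{e:sym} at the origin. By recentring, it is $\Omega$-symmetric. Theorem \ref{t:sym} shows that $s=n$ is an integer and that $\mathcal T(x)$ contains a flat measure.

Let $\Omega$ be $n$-nondegenerate, and suppose that $\mathcal T(x)$ also contains a measure $\nu_1$ which is not flat. We use the connectedness argument of Preiss \cite{preiss}. Take $\epsilon<\delta(\nu_1)$ as in Proposition \ref{p:isolated}. The function $r\mapsto\delta(\mu_{x,r})$ is continuous. So there are $r_i<R_i\to0$ with
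\[
\delta(\mu_{x,R_i})\to0,\qquad\delta(\mu_{x,r_i})=\epsilon,\qquad\delta(\mu_{x,r})\le\epsilon\quad\text{for }r_i\le r\le R_i .
\]
Flat measures are invariant under rescaling, so $R_i/r_i\to\infty$. A subsequential limit $\nu$ of $\mu_{x,r_i}$ therefore has $\delta(\nu)=\epsilon$, and $\delta(\nu_{0,R})\le\epsilon$ for all $R\ge1$. This contradicts Proposition \ref{p:isolated}. Hence all tangent measures at $x$ are flat, and the Marstrand--Mattila criterion applies.
\end{proof}

\section{A counterexample for continuous kernels}\label{s:counter}

We now prove Theorem \ref{t:counter}. Write $s=j+\sigma$, where $j\ge3$ is an integer and $1<\sigma\le2$. The measure will live on the product of $\R^j$ and a snowflake curve of dimension $\sigma$. The curve is given by a lacunary series, as in Assouad's embedding \cite{assouad}. We arrange that the direction of any chord determines the shape of the curve around that chord. The kernel can then cancel the contribution of each long chord by means of a chain of short ones.

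\subsection{The curve}
Let $\T$ be the unit circle, and let $\alpha\in\T$ not be a root of unity. Let
\[
\Sigma=\{\omega\in\T^\Z:\omega_{k+1}=\omega_k^2\text{ for all }k\},\qquad e(t)=(e^{i2^kt})_{k\in\Z}\in\Sigma .
\]
For $\xi=(u,\omega,h)$ in $X=\T\times\Sigma\times(\R\setminus\{0\})$, define a finite complex measure on $\T$ by
\[
c(\xi)=\sum_{k\in\Z}2^{-k/\sigma}\,\omega_k\sin(2^kh)\,\delta_{u\alpha^k}.
\]
The shift $S(u,\omega,h)=(u\alpha,(\omega_{k+1})_k,2h)$ satisfies $c(S\xi)=2^{1/\sigma}c(\xi)$. Every $S$-orbit meets the compact set $X_0=\{1\le|h|\le2\}$.

\begin{lemma}\label{l:chords}
There are an even integer $q\ge4$ and a bounded real-linear map $A:H^{-2}(\T)\to\R^q$ such that $|Ac(\xi)|\sim|h|^{1/\sigma}$, and such that for $r,r'>0$,
\[
\frac{Ac(\xi)}r=\frac{Ac(\xi')}{r'}\quad\Longleftrightarrow\quad(\xi',r')=(S^l\xi,2^{l/\sigma}r)\text{ for some }l\in\Z .
\]
\end{lemma}

\begin{proof}
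We first prove the equivalence without $A$. Suppose that $c(\xi)=\rho\,c(\xi')$ with $\rho>0$. The two measures have a common atom, so after a shift $u=u'$. Then $\omega_k\sin(2^kh)=\rho\,\omega_k'\sin(2^kh')$ for all $k$. For very negative $k$ these terms are nonzero, and dividing consecutive ones gives $\omega_k\cos(2^kh)=\omega_k'\cos(2^kh')$. Hence $\omega=\omega'$ and $|h|=|h'|$. It follows that $h=h'$ and $\rho=1$.

We now project, following Ma\~n\'e \cite{mane}. Up to an error $O(\epsilon)$ in $H^{-2}$, the series for $\xi\in X_0$ may be truncated at $|k|\le K$, where $K\sim\log(1/\epsilon)$. The truncated sum is an $\epsilon^{-C}$-Lipschitz function of $(u,\omega_{-K},h)$. Thus
\[
\mathcal Z=\{c(\xi)-\rho\,c(\xi'):\xi,\xi'\in X_0,\ \rho\ge0\}\setminus\{0\}
\]
is a countable union of compact sets, each of which has $\epsilon$-nets with $O(\epsilon^{-D})$ points, for a fixed $D$.

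Take $q>D$. Let the components of $A$ be real inner products with independent Gaussian vectors of full support in $H^{-2}$. On each of the compact sets, the variance of these components is bounded below. So for fixed $B$, the probability that $\|A\|\le B$ and $A$ vanishes somewhere on the set is $O(\epsilon^{q-D})$ for every $\epsilon>0$. Almost surely, then, $A$ has no zero on $\mathcal Z$. This gives the equivalence. Taking $\rho=0$ gives $|Ac|\sim1$ on $X_0$, and the estimate on $X$ follows by shifting.
\end{proof}

Define
\[
\Phi(t)=A\sum_{k\in\Z}2^{-k/\sigma}\,\frac{e^{i2^kt}-1}{2i}\,\delta_{\alpha^k},\qquad t\in\R .
\]
Then $\Phi(p+h)-\Phi(p-h)=Ac(1,e(p),h)$. In particular $|\Phi(t)-\Phi(t')|\sim|t-t'|^{1/\sigma}$.

\begin{lemma}\label{l:reroute}
There is a compact annulus $\mathcal A\subset\{0<|w|<1/2\}$ with the following property. For every continuous odd $k_0:\R^q\to\R^q$ supported in $\{1/2\le|w|\le1\}$, there is a continuous odd $k_1$ supported in $\mathcal A$ such that $\|k_1\|_\infty\lesssim\|k_0\|_\infty$ and
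\begin{equation}\label{e:null}
\int_\R(k_0+k_1)\Big(\frac{\Phi(t')-\Phi(t)}r\Big)\,dt'=0\qquad(t\in\R,\ r>0).
\end{equation}
\end{lemma}

\begin{proof}
For a large integer $M$, put
\[
k_1\Big(\frac{Ac(u,\omega,h)}r\Big)=-M\sum_{l=1}^Mk_0\Big(\frac{Ac\big(u,\ \omega\,e((2l-M-1)h),\ Mh\big)}r\Big).
\]
The right side is continuous, odd in $h$, and invariant under $(\xi,r)\mapsto(S\xi,2^{1/\sigma}r)$. The map $(\xi,r)\mapsto Ac(\xi)/r$ is proper from $X_0\times(0,\infty)$ to $\R^q\setminus\{0\}$. So by Lemma \ref{l:chords}, the formula defines a continuous odd function on a closed subset of $\R^q\setminus\{0\}$. It is supported where $|w|\sim M^{-1/\sigma}$. Fix $M$ so that this region lies in $B(0,1/4)$. Extend the function by Tietze's theorem, multiply by a fixed cutoff, and take the odd part.

Fix $t$ and $r$, and set
\[
\kappa(p,h)=k_0\Big(\frac{\Phi(p+h)-\Phi(p-h)}r\Big),\qquad I(b)=\int_\R\kappa(t+bh,h)\,dh .
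\]
Since $\kappa$ is odd in $h$, the function $I$ is odd. Substitute $t'=t+2h$ in \eqref{e:null}. The contribution of $k_0$ is $2I(1)$. That of $k_1$ is
\[
-2M\sum_{l=1}^M\int_\R\kappa\big(t+(2l-M)h,\,Mh\big)\,dh=-2\sum_{l=1}^MI\Big(\frac{2l-M}M\Big)=-2I(1).\qedhere
\]
\end{proof}

\subsection{The kernel}
Choose a continuous path $R:[0,1]\to SO(q)$ such that $R(0)=I$, $R(u+\frac12)=-R(u)$ for $u\le\frac12$, and the values of $R$ span the space of $q\times q$ matrices. This is possible because $q\ge4$ is even. Then $\int_0^1R=0$, and the linear map $\mathcal G(B)=\int_0^1\langle B,R(u)\rangle R(u)\,du$ is invertible. For small matrices $B$, the function $p_B=1+\langle\mathcal G^{-1}B,R\rangle$ is a positive probability density on $[0,1]$, and $\int_0^1Rp_B=B$.

For $\theta\in\bS^{j-1}$, let $U(\theta)$ be the normalised measure of $\{\theta':|\theta_1'|\le|\theta_1|\}$. If $\theta$ is uniformly distributed, so is $U(\theta)$. Let $H_B$ be the odd homeomorphism of $\bS^{j-1}$ which changes $|\theta_1|$ by an increasing function, keeps the sign of $\theta_1$ and the direction of $(\theta_2,\dots,\theta_j)$, and gives $U\circ H_B$ the density $p_B$. It depends continuously on $B$, and $H_0$ is the identity.

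Let $0<\epsilon<1/2$. Let $\beta:[0,1]\to[0,1]$ be continuous, with $\beta=1$ on $[0,1-\epsilon]$ and $\beta(1)=0$. For $|w|\le1$, put
\[
\varrho(w)=(1-|w|^2)^{j/2-1},\qquad k_0(w)=\varrho(w)\int_0^1R\big(\beta(|w|)u\big)w\,du,
\]
and extend $k_0$ by zero. It vanishes for $|w|\le1-\epsilon$. Since $j\ge3$, it is continuous and $\|k_0\|_\infty\lesssim\epsilon^{1/2}$. Take $k_1$ from Lemma \ref{l:reroute}, and put
\[
B(w)=\frac{k_1(w)\,w^T}{|w|^2\varrho(w)} .
\]
This matrix is continuous and even in $w$, and supported in $\mathcal A$. Fix $\epsilon$ so small that every $H_{B(w)}$ is defined.

Let $d=j+q$. For $(v,w)\in\bS^{d-1}\subset\R^j\times\R^q$ with $v\ne0$, define
\[
\Omega(v,w)=\Big(|v|\theta',\ R\big(\beta(|w|)U(\theta')\big)w\Big),\qquad\theta'=H_{B(w)}\Big(\frac v{|v|}\Big),
\]
and set $\Omega(0,w)=(0,w)$. This map first moves $v$, keeping $|v|$ and $w$ fixed, and then rotates $w$, keeping $|w|$ and the new $v$ fixed. Both steps are odd continuous bijections of the sphere. So $\Omega$ is an odd homeomorphism.

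Fix $w$ with $|w|<1$, and average $\Omega(\sqrt{1-|w|^2}\,\theta,w)$ over $\theta\in\bS^{j-1}$. The first component is odd in $\theta$, so its average is zero. By construction, the average of the second is $(k_0+k_1)(w)/\varrho(w)$.

\begin{proof}[Proof of Theorem \ref{t:counter}]
Let $\nu$ be the image of Lebesgue measure on $\R^j\times\R$ under $(v,t)\mapsto(v,\Phi(t))$. It is Ahlfors $s$-regular. Let $x=(v_0,\Phi(t))$ and $\phi\in C_c^\infty(0,\infty)$. Use polar coordinates in $v-v_0$, with $r=|y-x|$ as the radial variable. This shows that the first component of the integral in \eqref{e:sym} is zero, and that the second is a constant multiple of
\[
\int_0^\infty\phi(r^2)\,r^{j-1}\int_\R(k_0+k_1)\Big(\frac{\Phi(t')-\Phi(t)}r\Big)\,dt'\,dr .
\]
This vanishes by \eqref{e:null}. So $\nu$ is $\Omega$-symmetric.

By the Arzel\`a--Ascoli theorem, the support of any limit of $\nu$ is $\R^j\times\widetilde\Phi(\R)$, where $|\widetilde\Phi(t)-\widet\Phi(t')|\sim|t-t'|^{1/\sigma}$. It is therefore homeomorphic to $\R^{j+1}$. Since $j+1<s$, no limit is flat. If $s$ is an integer, a rectifiable subset of positive measure would give a flat tangent measure, so $\nu$ is purely unrectifiable.
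\end{proof}

\section{Appendix}

Here we prove Lemma \ref{l:remez}. For a plurisubharmonic function $u\not\equiv-\infty$, put
\[
M(x,t)=\max_{\overline B_\C(x,t)}u,\qquad\Delta(x,t)=M(x,et)-M(x,t).
\]
We use two standard facts \cite{hormander}. First, $M(x,t)$ is a nondecreasing convex function of $\log t$. Second, a sequence of plurisubharmonic functions on a domain which is locally bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function.

\begin{lemma}\label{l:slope}
There is $\Lambda=\Lambda(d,\gamma)\ge4$ with the following property. If $E$ is $\gamma$-diffuse, $x\in E$, and $u$ is plurisubharmonic near $\overline B_\C(x,et)$, then there is $x'\in E$ with
\[
|x'-x|\le t/\Lambda,\qquad\Delta(x',t/\Lambda^2)\le(1-1/\Lambda)\,\Delta(x,t).
\]
\end{lemma}

\begin{proof}
If $\Delta(x,t)=0$, then $u$ is constant on $B_\C(x,et)$ and there is nothing to prove. Suppose that the lemma fails for $\Lambda_i\to\infty$ and functions $u_i$. Normalise so that $x=0$, $t=\Lambda_i$, $\Delta(0,\Lambda_i)=1$ and $M(0,1)=0$. By convexity, $u_i(z)\le\log^+|z|$ for $|z|\le\Lambda_i$.

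Let $p$ be one of the vertices of a simplex of volume at least $\gamma$ in $E\cap\overline B(0,1)$. Then $\Delta(p,1/\Lambda_i)>1-1/\Lambda_i$, and convexity gives
\[
M(p,t)\le\log2+(1-1/\Lambda_i)\log t\qquad(e/\Lambda_i\le t\le1).
\]
Passing to a subsequence, we obtain a plurisubharmonic $u\not\equiv-\infty$ on $\C^d$ and affinely independent points $p_0,\dots,p_d\in\R^d$ such that $u(z)\le\log|z-p_k|+C$ for all $z$ and $k$.

For $w\ne0$, the function $\zeta\mapsto u(p_k+\zeta w)-\log|\zeta|$ is subharmonic and bounded above on $\C\setminus\{0\}$. So it is constant, possibly $-\infty$. Thus dilation by $\zeta$ about $p_k$ adds $\log|\zeta|$ to $u$. Composing with the dilation by $1/\zeta$ about $p_0$, we see that $u$ is invariant under translation by $(\zeta^{-1}-1)(p_k-p_0)$. These vectors generate $\C^d$, so $u$ is a finite constant. This contradicts $u(p_0)=-\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:remez}]
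We may assume that $f\not\equiv0$. Let $u=\log(|f|/A)\le0$, $t_k=\rho\Lambda^{-2k}$ and $x_0=x$. Lemma \ref{l:slope} gives points $x_k\in E$ with $|x_{k+1}-x_k|\le t_k/\Lambda$ and
\[
\Delta_k:=\Delta(x_k,t_k)\le(1-1/\Lambda)^k\Delta_0 .
\]
By inclusion of balls,
\[
M(x_k,t_k)\le M(x_{k+1},\tfrac54t_k)\le M(x_{k+1},2t_k)\le M(x_k,t_k)+\Delta_k .
\]
Convexity then gives $M(x_{k+1},t_{k+1})\ge M(x_k,t_k)-C\Delta_k$, where $C=C(\Lambda)$. The points $x_k$ converge to some $x_\infty\in E\cap B(x,\rho)$, and by upper semicontinuity $u(x_\infty)\ge M(x,\rho)-C\Lambda\Delta_0$. Since $u\le0$, we have $\Delta_0\le-M(x,\rho)$. Therefore
\[
(1+C\Lambda)\,M(x,\rho)\le u(x_\infty)\le\log(\epsilon/A),
\]
which is the lemma with $\kappa=(1+C\Lambda)^{-1}$.
\end{proof}

\end{document}
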